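\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}

\title{\LARGE\bf Extreme Points of Rotation Sets:\\ a Self-Similar Example with Uncountably Many}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The rotation set of a torus homeomorphism isotopic to the identity is a compact convex subset of the plane. We answer the question of whether it can have uncountably many extreme points: it can, even for a $C^1$ diffeomorphism. The extreme points of our example include an explicit Cantor set of positive Hausdorff dimension, the attractor of two projective maps with integer coefficients. No point of this Cantor set is the rotation vector of a periodic orbit. The diffeomorphism is the time-one map of a vector field on the three-torus which contains two squeezed copies of itself. Each copy comes with a monotone map that controls the displacement of every orbit.
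\end{abstract}

\section{Introduction}

Rotation sets are the two-dimensional analogue of Poincar\'e's rotation number. In the form introduced by Misiurewicz and Ziemian \cite{mz}, the rotation set of a torus homeomorphism collects the average velocities of long orbit segments in the universal cover. It is always compact and convex, and a basic problem is to decide which compact convex sets occur. Polygons with rational vertices do, and so do certain polygons with a countable infinity of vertices.

To our knowledge every example found so far has only countably many extreme points. Whether this must be so is a long-standing question; see \cite{bch} for the state of the realization problem. There is some reason to expect it. Orbits with different velocities have to get around one another on a surface, and in doing so they force new orbits, which may swallow the extreme points one was trying to create. We will see that this effect can be controlled for a continuum of velocities at once.

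\paragraph{Contributions}
\begin{itemize}
\item We construct a $C^1$ diffeomorphism of $\T^2$, isotopic to the identity, whose rotation set has uncountably many extreme points (Theorem~\ref{thm:main}). They include a Cantor set of positive Hausdorff dimension, which is described by two integer matrices (Example~\ref{ex:cantor}).

\item No point of this Cantor set is rational. The diffeomorphism therefore has uncountably many nonatomic ergodic measures with distinct extreme rotation vectors, and its rotation set is not the convex hull of any countable set (Corollary~\ref{cor:measures}).

\item The method is a way of splitting one extreme point into two which can be repeated forever. A copy of the three-torus is cut along thin walls and squeezed into a neighborhood of a graph. Two such graphs can be kept away from each other and from the walls (Proposition~\ref{prop:place}), while the maps which undo the squeezing preserve a cone of velocities (Proposition~\ref{prop:sub}).
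\end{itemize}
We do not determine the whole boundary of the rotation set, and we do not decide whether a disk can be a rotation set.

\paragraph{Related Literature}
The closest results are those on realization. Kwapisz showed that every convex polygon with rational vertices is a rotation set \cite{k1}. He then built a $C^1$ diffeomorphism whose rotation set has infinitely many vertices \cite{k2}. Boyland, de Carvalho, and Hall \cite{bch} described all the rotation sets in a one-parameter family of homeomorphisms, many of them with infinitely many extreme points. In all these examples the extreme points form a countable set.

In the other direction, Le Calvez and Tal \cite{lt} proved that the boundary of a rotation set cannot contain a segment of irrational slope with a rational point in its interior. Passeggi \cite{p} showed that for an open and dense set of homeomorphisms the rotation set is a (possibly degenerate) rational polygon. Addas-Zanata \cite{az} showed that an irrational extreme point makes the rotation set unstable under perturbation.

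Uncountably many extreme points are known to occur when displacement is replaced by a general observable. Bousch's example over the doubling map has them \cite{bousch}, and over a full shift every compact convex set occurs \cite{kw}. In those settings there is no surface to force unwanted orbits.

A similar phenomenon appears in work of Stein, Ozdaglar, and Parrilo \cite{sop} in game theory. They study a convex set of measures on a square, defined by one condition for each coordinate. Its evident extreme points are carried by cycles, and they find many more by meeting both conditions along an irrational rotation. We too use translations in place of cycles. A translation can be made to drift in any direction, which is what allows it to split in two. No theorem of \cite{sop} is needed below.

Several ingredients are borrowed. Opening gaps along orbits of a rotation goes back to Denjoy \cite{denjoy}, and Denjoy's circle maps already underlie \cite{k2}. Passing to ever longer periods is in the spirit of Anosov and Katok \cite{ak}. Bounding averages by functions which are monotone along orbits is standard in ergodic optimization, as in \cite{bousch}.

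\paragraph{Outline}
Section~\ref{sec:example} defines rotation sets and describes the Cantor set, using only linear algebra. Section~\ref{sec:flow} constructs the vector field. Section~\ref{sec:extreme}, which begins with a roadmap, shows that the Cantor set consists of extreme rotation vectors. Section~\ref{sec:future} lists some remaining questions.

\section{Description of the example}\label{sec:example}

We use the maximum norm on vectors and write $e_3=(0,0,1)$. A set or function on $\R^3$ is \emph{periodic} if it is invariant under translation by $\Z^3$. Let
\[
\cO=\R^3_{\geq0},\qquad \cS=\{u\in\R^3: |u_1|,|u_2|\leq2,\ u_3=1\}.
\]

\begin{definition}
Let $f$ be a homeomorphism of $\T^2=\R^2/\Z^2$ isotopic to the identity and let $F$ be a lift to $\R^2$. The \textbf{rotation set} $\rho(F)$ is the set of all limits of sequences $(F^{n_j}(z_j)-z_j)/n_j$ with $z_j\in\R^2$ and $n_j\to\infty$.
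\end{definition}

The set $\rho(F)$ is compact and convex \cite{mz}. We identify $v\in\R^2$ with $(v,1)\in\R^3$, and so regard $\rho(F)$ as a subset of $\R^3$.

A periodic $C^1$ vector field $X:\R^3\to\cS$ gives such a map. Its time-one map sends $(z,0)$ to a point $(F(z),1)$. The map $F$ is a $C^1$ diffeomorphism commuting with $\Z^2$, and the flow provides an isotopy from the induced map of $\T^2$ to the identity. In this case we write $\rho(X)$ for $\rho(F)$.

\begin{assumption}\label{as:constants}
Throughout, $p=1/40$ and $N$ is a sufficiently large integer. We put
\[
Q=N(N+1),\qquad \alpha=(\alpha_1,\alpha_2)=\Bigl(\frac1N,\,-\frac1{N+1}\Bigr).
\]
The letter $C$ denotes constants which depend neither on $N$ nor on the parameter $\kappa$ introduced in Section~\ref{sec:flow}.
\end{assumption}

Define three integer matrices of determinant $\pm1$ by
\begin{align*}
E_+x&=(x_2+x_3,\ x_1+2x_2+x_3,\ x_3),\\
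E_-x&=(x_1+x_3,\ 2x_1+x_2+x_3,\ x_3),\\
Rx&=(Nx_1-x_3,\ (N+1)x_2+x_3,\ x_1+x_2),
\end{align*}
and let $B_\pm=(RE_\pm)^{-1}\in GL_3(\Z)$. It is convenient to use the linear coordinates
\[
\lambda_1(x)=\frac{x_1}{N},\qquad \lambda_2(x)=\frac{x_2}{N+1},\qquad s(x)=Q\bigl(x_3-\lambda_1(x)-\lambda_2(x)\bigr).
\]
They preserve volume, and in terms of them
\begin{align}
x&=\bigl(N\lambda_1,\ (N+1)\lambda_2,\ \lambda_1+\lambda_2+s/Q\bigr),\label{eq:coords}\\
B_\pm x&=E_\pm^{-1}\bigl(\lambda_1+\alpha_1s,\ \lambda_2+\alpha_2s,\ s\bigr).\label{eq:B}
\end{align}
The columns of $R$ generate $\Z^3$. Their coordinates $(\lambda_1,\lambda_2,s)$ are
\begin{equation}\label{eq:lattice}
(1,0,0),\qquad(0,1,0),\qquad(-\alpha_1,-\alpha_2,1).
\end{equation}

For $u\in\cS$ we have $Q/2\leq s(u)\leq2Q$. Hence the function
\[
h(u)=\bigl(\lambda_1(u),\lambda_2(u)\bigr)/s(u)
\]
and its first two derivatives along $\cS$ are bounded by $CN^{-3}$. For $\xi\in\R^2$,
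\begin{equation}\label{eq:Einv}
\begin{split}
E_+^{-1}(\xi,1)&=(1-2\xi_1+\xi_2,\ -1+\xi_1,\ 1),\\
E_-^{-1}(\xi,1)&=(-1+\xi_1,\ 1-2\xi_1+\xi_2,\ 1).
\end{split}
\end{equation}
Thus $\cS_\pm=\{E_\pm^{-1}(\xi,1):|\xi|\leq1/10\}$ are disjoint compact subsets of $\cS$.

\begin{example}\label{ex:cantor}
By \eqref{eq:B}, the projective maps induced by $B_\pm$ on $\cS$ are
\[
\beta_\pm(u)=\frac{B_\pm u}{s(u)}=E_\pm^{-1}\bigl(\alpha+h(u),1\bigr).
\]
They are injective contractions of $\cS$ into $\cS_\pm$. For a word $c=c_1\cdots c_k$ in the two signs, write $\beta_c=\beta_{c_1}\circ\cdots\circ\beta_{c_k}$ and $B_c=B_{c_1}\cdots B_{c_k}$. Then
\begin{equation}\label{eq:mult}
B_cu=m\,\beta_c(u)\quad\text{for some }m\geq(Q/2)^k.
\end{equation}
For an infinite word $\omega$, the sets $\beta_c(\cS)$, with $c$ a prefix of $\omega$, shrink to a point $v_\omega$. Let $\cE$ be the set of these points. Since $\cS_+\cap\cS_-=\emptyset$, the map $\omega\mapsto v_\omega$ is a homeomorphism onto $\cE$, so $\cE$ is a Cantor set.

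The maps $\beta_\pm$ are also bi-Lipschitz. So there is a $\delta>0$ such that $|v_\omega-v_{\omega'}|\geq\delta^k$ whenever $\omega$ and $\omega'$ first differ in position $k$. Reading $\omega$ as a binary expansion therefore gives a H\"older map of $\cE$ onto $[0,1]$, and $\cE$ has positive Hausdorff dimension.
\end{example}

Two more facts about these matrices will be needed. Define the convex cones
\[
\Lambda_\pm=\{x:\ y=E_\pm x\text{ satisfies }y_3\geq0,\ y_1\geq y_3/2,\ y_2\geq y_3/2\}.
\]
Write $u_\perp=(u_1,u_2)$, and call $u\in\R^3$ \emph{flat} if $|u_3|\leq|u_\perp|/10$.

\begin{proposition}\label{prop:linear}
For either choice of sign:
\begin{enumerate}
\item $\Lambda_\pm$ contains $\cO$ and $\cS_\mp$;
\item if $u$ is flat, then $u'=B_\pm^{-1}u$ is flat and $|u'_\perp|\geq|u_\perp|$.
\end{enumerate}
\end{proposition}

\begin{proof}
The two signs are exchanged by swapping the first two coordinates, so we treat $+$. The columns of $E_+$ are $(0,1,0)$, $(1,2,0)$, and $(1,1,1)$, which gives $\cO\subseteq\Lambda_+$. By \eqref{eq:Einv},
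\[
E_+E_-^{-1}(\xi,1)=(2-2\xi_1+\xi_2,\ 2-3\xi_1+2\xi_2,\ 1),
\]
which gives $\cS_-\subseteq\Lambda_+$.

For the second claim let $y=E_+u$, so that $u=(y_2-2y_1+y_3,\ y_1-y_3,\ y_3)$. Then $|u_\perp|\leq3|y_\perp|+|u_\perp|/10$. Hence $|y_\perp|\geq\frac3{10}|u_\perp|$ and $|y_3|\leq|y_\perp|$. The vector $u'=Ry$ therefore satisfies $|u'_\perp|\geq(N-1)|y_\perp|$ and $|u'_3|\leq2|y_\perp|$. Both assertions follow for $N\geq21$.
\end{proof}

\section{Construction of the flow}\label{sec:flow}

We want a flow that contains two copies of itself, embedded by maps which stay a bounded distance from $B_+$ and $B_-$. Two copies of the whole three-torus cannot be disjoint, so the embeddings have to be discontinuous. We obtain them by replacing each of $\lambda_1$ and $\lambda_2$ in \eqref{eq:B} with a staircase.

Fix a smooth function $\varphi:\R\to[0,1]$ which vanishes outside $(-1,1)$ and satisfies $\sum_{k\in\Z}\varphi(s-k)=1$ and $|\varphi'|\leq2$. For $i\in\{1,2\}$, $k\in\Z$, and a parameter $\kappa\in[0,1)$, define
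\begin{align*}
r_{i,k}(\lambda)&=p\Bigl\lfloor\frac{\lambda+k\alpha_i}{p}\Bigr\rfloor-k\alpha_i,\\
G_i(\lambda,s)&=\kappa\lambda+(1-\kappa)\sum_{k\in\Z}\varphi(s-k)\,r_{i,k}(\lambda).
\end{align*}
Each $r_{i,k}$ is nondecreasing, with $r_{i,k}(\lambda)\in(\lambda-p,\lambda]$. For $s\in[k,k+1]$ the sum has only two terms, so
\[
\partial_sG_i=(1-\kappa)\,\varphi'(s-k)\,(r_{i,k}-r_{i,k+1}).
\]
Consequently, for $\lambda'\geq\lambda$,
\begin{equation}\label{eq:G}
G_i(\lambda',s)-G_i(\lambda,s)\geq\kappa(\lambda'-\lambda),\qquad|G_i(\lambda,s)-\lambda|\leq p,\qquad|\partial_sG_i|\leq2p.
\end{equation}
We also have $r_{i,k}(\lambda+1)=r_{i,k}(\lambda)+1$ and $r_{i,k+1}(\lambda-\alpha_i)=r_{i,k}(\lambda)-\alpha_i$. By \eqref{eq:lattice}, the function $x\mapsto G_i(\lambda_i(x),s(x))-\lambda_i(x)$ is therefore periodic.

\begin{definition}
Given offsets $a_\pm\in\R^3$, the \textbf{squeezing maps} are
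\[
V_\pm(x)=a_\pm+E_\pm^{-1}\bigl(G_1(\lambda_1,s)+\alpha_1s,\ G_2(\lambda_2,s)+\alpha_2s,\ s\bigr),
\]
where $\lambda_1,\lambda_2,s$ are the coordinates of $x$. The set of \textbf{walls} is
\[
W=\{x:\ \lambda_i(x)+k\alpha_i\in p\Z\text{ and }|s(x)-k|\leq1\text{ for some }i\in\{1,2\},\ k\in\Z\}.
\]
\end{definition}

The set $W$ is closed and periodic, and $V_\pm-B_\pm$ is bounded and periodic. Near a point outside $W$, each term $\varphi(s-k)r_{i,k}(\lambda_i)$ either vanishes or has constant second factor. So $V_\pm$ is smooth off $W$, and there
\begin{equation}\label{eq:dV}
dV_\pm(x)u=E_\pm^{-1}\Bigl(\kappa\bigl(\lambda_1(u),\lambda_2(u)\bigr)+s(u)\,w(x),\ s(u)\Bigr),
\end{equation}
where $w_i(x)=\alpha_i+\partial_sG_i(\lambda_i(x),s(x))$. The function $w$ is periodic and smooth off $W$, and $|w|\leq1/N+2p$. In particular, for $x\notin W$ and $u\in\cS$,
\begin{equation}\label{eq:push}
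\frac{dV_\pm(x)u}{s(u)}=E_\pm^{-1}\bigl(w(x)+\kappa h(u),1\bigr)\in\cS_\pm.
\end{equation}

The next proposition is the main reason for taking $N$ large. The walls lie in level sets of $\lambda_1$ and $\lambda_2$, and these coordinates change by only $O(1/N)$ along a curve of bounded length. A random translate of such a curve is thus unlikely to hit a wall.

\begin{proposition}\label{prop:place}
There exist $a_+,a_-\in\R^3$ and $\kappa\in(0,1)$ such that the closures of $V_+(\R^3)$ and $V_-(\R^3)$ are disjoint from each other and from $W$.
\end{proposition}

\begin{proof}
Let $S_\pm$ be the image of $V_\pm$ when $\kappa=0$ and $a_\pm=0$. By \eqref{eq:lattice}, every point is equivalent modulo $\Z^3$ to one with $\lambda_1,\lambda_2\in[0,1)$ and $s\in[0,1]$. For such $s$ only $k=0$ and $k=1$ contribute to $G_i$. The pair $(r_{i,0},r_{i,1})$ takes at most $81$ values on $[0,1)$. Hence $S_\pm$ is the union of the integer translates of at most $81^2$ smooth arcs $\gamma:[0,1]\to\R^3$, parametrized by $s$. The velocity of each arc lies in $\cS_\pm$, because $|\alpha_i+\partial_sG_i|\leq1/10$.

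Similarly, $W$ is the union of the integer translates of the $80$ rectangles
\[
\Pi=\{\lambda_i=jp,\quad0\leq\lambda_{3-i}\leq1,\quad|s|\leq1\},\qquad i\in\{1,2\},\quad0\leq j<40.
\]
In the volume-preserving coordinates $(\lambda_1,\lambda_2,s)$, such a rectangle has area $2$. The map $(x,t)\mapsto x-\gamma(t)$ on $\Pi\times[0,1]$ has Jacobian $|\lambda_i(\gamma'(t))|\leq2/N$, so its image has volume at most $4/N$. The set of $a\in\R^3/\Z^3$ for which $a+S_\pm$ meets $W$ therefore has measure at most $80\cdot81^2\cdot4/N$, which is less than $1$.

Choose $a_+$ so that $a_++S_+$ misses $W$. The set $a_++S_+-S_-$ is a countable union of smooth images of squares, so it has measure zero. We may thus choose $a_-$ outside it in such a way that $a_-+S_-$ also misses $W$. The three sets $a_++S_+$, $a_-+S_-$, and $W$ are now closed, periodic, and pairwise disjoint, so they lie at positive distance from one another. Raising $\kappa$ from zero moves $V_\pm$ uniformly by at most $3p\kappa$. Any sufficiently small $\kappa>0$ will do.
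\end{proof}

From now on we fix such $a_\pm$ and $\kappa$. Although the squeezing maps are discontinuous, they can be undone by Lipschitz maps which respect the cones.

\begin{proposition}\label{prop:U}
For each sign there is a map $U_\pm:\R^3\to\R^3$ such that:
\begin{enumerate}
\item $U_\pm\circ V_\pm$ is the identity, and $U_\pm-B_\pm^{-1}$ is bounded;
\item $U_\pm$ is Lipschitz with constant at most $CN/\kappa$;
\item if $z'-z\in\Lambda_\pm$, then $U_\pm(z')-U_\pm(z)\in\cO$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H_i(\eta,s)=\inf\{\lambda:G_i(\lambda,s)\geq\eta\}$. Given $z$, put
\[
y=E_\pm(z-a_\pm),\qquad s=y_3,\qquad\lambda_i=H_i(y_i-\alpha_is,\,s),
\]
and let $U_\pm(z)$ be the point \eqref{eq:coords} with these coordinates.

Since $G_i$ is strictly increasing in $\lambda$, we have $H_i(G_i(\lambda,s),s)=\lambda$. By \eqref{eq:G}, $|H_i(\eta,s)-\eta|\leq p$. Together with \eqref{eq:B}, these give the first claim.

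If $G_i(\lambda,s)\geq\eta$ and $d\geq0$, then \eqref{eq:G} gives $G_i(\lambda+d,s')\geq\eta+\kappa d-2p|s'-s|$. Therefore
\[
H_i(\eta',s')\leq H_i(\eta,s)+\frac{|\eta'-\eta|+2p|s'-s|}{\kappa}.
\]
Exchanging the two points and using \eqref{eq:coords} proves the second claim.

Finally, suppose that $\eta'-\eta\geq2p|s'-s|$. Then $G_i(\lambda,s')\geq\eta'$ implies $G_i(\lambda,s)\geq\eta$, so $H_i(\eta',s')\geq H_i(\eta,s)$. In passing from $z$ to $z'$ with $z'-z\in\Lambda_\pm$, the coordinate $s$ increases by some $\sigma\geq0$, and $y_i-\alpha_is$ increases by at least $(\frac12-\frac1N)\sigma\geq2p\sigma$. Thus none of $\lambda_1,\lambda_2,s$ decreases, and the third claim follows from \eqref{eq:coords}.
\end{proof}

By \eqref{eq:dV}, the derivative of $V_\pm$ is invertible off $W$. So $V_\pm$ is a diffeomorphism from $\R^3\setminus W$ onto an open periodic set $\Omega_\pm$, with inverse $U_\pm$. The sets $\Omega_+$ and $\Omega_-$ are disjoint. Using Proposition~\ref{prop:place}, fix a smooth periodic function $\chi:\R^3\to[0,1]$ which vanishes near $W$ and equals $1$ near the closure of $V_+(\R^3)\cup V_-(\R^3)$.

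\begin{proposition}\label{prop:field}
There is a periodic $C^1$ vector field $X:\R^3\to\cS$ which equals $e_3$ outside $\Omega_+\cup\Omega_-$ and satisfies
\begin{equation}\label{eq:X}
X(V_\pm(x))=(1-\chi(x))\,e_3+\chi(x)\,\frac{dV_\pm(x)X(x)}{s(X(x))}\qquad\text{for all }x\notin W.
\end{equation}
\end{proposition}

\begin{proof}
Given a periodic $C^1$ field $X:\R^3\to\cS$, define $\cT X$ at $V_\pm(x)\in\Omega_\pm$ by the right side of \eqref{eq:X}, and put $\cT X=e_3$ elsewhere. By \eqref{eq:push}, $\cT X$ is periodic and takes values in $\cS$. It is $C^1$, because the image under $V_\pm$ of the support of $\chi$ is a subset of $\Omega_\pm$ which is compact modulo $\Z^3$.

Again by \eqref{eq:push}, on $\Omega_\pm$ we can write
\[
\cT X=Y+\kappa\,(\chi\circ U_\pm)\,E_\pm^{-1}\bigl(h\circ X\circ U_\pm,\,0\bigr),
\]
where $Y$ is a smooth periodic field on $\R^3$ that does not depend on $X$. Recall that $h$, $dh$, and $d^2h$ are bounded by $CN^{-3}$, and that $\kappa\,dU_\pm$ is bounded by $CN$. The chain rule gives, in the supremum norm,
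\begin{align*}
\|\cT X-\cT\tilde X\|&\leq CN^{-3}\|X-\tilde X\|,\\
\|d(\cT X)\|&\leq L+CN^{-2}\|dX\|,\\
\|d(\cT X-\cT\tilde X)\|&\leq L\bigl(1+\|d\tilde X\|\bigr)\|X-\tilde X\|+CN^{-2}\|d(X-\tilde X)\|.
\end{align*}
Here $L$ may depend on $N$, $\kappa$, and $\chi$, but not on $X$ or $\tilde X$. Since $N$ is large, $CN^{-2}\leq1/2$.

Start from $X^{(0)}=e_3$ and let $X^{(n+1)}=\cT X^{(n)}$. The first inequality shows that $\|X^{(n+1)}-X^{(n)}\|=O(2^{-n})$, and the second shows that $\|dX^{(n)}\|\leq2L$. By the third, the numbers $b_n=\|d(X^{(n+1)}-X^{(n)})\|$ satisfy $b_n\leq b_{n-1}/2+O(2^{-n})$, so they are summable. Hence $X^{(n)}$ converges in $C^1$ to a fixed point of $\cT$.
\end{proof}

\section{Extreme rotation vectors}\label{sec:extreme}

Let $X$ be the field of Proposition~\ref{prop:field}. We now show that every point of the Cantor set $\cE$ is an extreme point of $\rho(X)$.

\paragraph{Roadmap}
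The argument has three parts.
\begin{itemize}
\item The squeezing maps carry orbits that stay in $\{\chi=1\}$ to orbits of the same kind. This gives $\cE\subseteq\rho(X)$ in Proposition~\ref{prop:lower}.
\item The maps $U_\pm$ do not carry orbits to orbits, but they preserve a larger class of curves (Proposition~\ref{prop:sub}). This confines $\rho(X)$ to one cone for each finite word (Proposition~\ref{prop:upper}).
\item Along an infinite word $\omega$, these cones leave no room in $\rho(X)$ for a segment centered at $v_\omega$. This gives Theorem~\ref{thm:main}.
\end{itemize}

\begin{proposition}\label{prop:lower}
The set $\cE$ is contained in $\rho(X)$.
\end{proposition}

\begin{proof}
The set $A=\{\chi=1\}$ is closed, periodic, and disjoint from $W$. It contains the images of $V_\pm$ in its interior. Suppose that $\gamma$ is an integral curve of $X$ lying in $A$. By \eqref{eq:X},
\[
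(V_\pm\circ\gamma)'=s(X(\gamma))\,X(V_\pm\circ\gamma).
\]
So $V_\pm\circ\gamma$ is a reparametrized integral curve. It lies in $A$, and its duration is at least $Q/2$ times that of $\gamma$.

Starting from a short integral curve through an interior point of $A$, we obtain integral curves in $A$ of arbitrarily long duration. Their midpoints accumulate modulo $\Z^3$, and the orbit of an accumulation point stays in $A$ for all time. Call this orbit $\gamma$. Since $\cS$ is compact and convex, there are times $t_j\to\infty$ for which $(\gamma(t_j)-\gamma(0))/t_j$ converges to some $u\in\cS$.

For a word $c=c_1\cdots c_k$ let $V_c=V_{c_1}\circ\cdots\circ V_{c_k}$. Then $V_c\circ\gamma$ is a reparametrized complete orbit, and $V_c-B_c$ is bounded. The displacement of this orbit between the parameters $0$ and $t_j$ is $t_j(B_cu+o(1))$, and the elapsed time is the third coordinate of that displacement. By \eqref{eq:mult}, its average velocities converge to $\beta_c(u)$. Moving the two endpoints along the orbit to integer heights changes the displacement by a bounded amount, so $\beta_c(u)\in\rho(X)$.

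As $c$ runs through the prefixes of $\omega$, the points $\beta_c(u)$ converge to $v_\omega$. Since $\rho(X)$ is closed, it contains $v_\omega$.
\end{proof}

For the upper bound we must account for all orbits, including those which enter and leave the two copies infinitely often. The following class of curves is designed for this purpose.

\begin{definition}
A locally Lipschitz curve $\gamma$ in $\R^3$ is \textbf{subordinate} if for almost every $t$ there are $b\geq0$ and $o\in\cO$ with $\gamma'(t)=b\,X(\gamma(t))+o$.
\end{definition}

\begin{proposition}\label{prop:sub}
If $\gamma$ is subordinate, then so are $U_+\circ\gamma$ and $U_-\circ\gamma$.
\end{proposition}

\begin{proof}
We treat $U_+$; the other case is symmetric. The curve $U_+\circ\gamma$ is locally Lipschitz. Fix a time $t$ at which both $\gamma$ and $U_+\circ\gamma$ are differentiable and $\gamma'(t)=bX(z)+o$, where $z=\gamma(t)$. Almost every $t$ has these properties.

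Suppose first that $z\notin\Omega_+$. By \eqref{eq:push} and \eqref{eq:X}, the vector $X(z)$ lies in the convex hull of $e_3$ and $\cS_-$. Proposition~\ref{prop:linear} then gives $\gamma'(t)\in\Lambda_+$. Since $U_+$ is Lipschitz,
\[
(U_+\circ\gamma)'(t)=\lim_{\varepsilon\downarrow0}\frac{U_+(z+\varepsilon\gamma'(t))-U_+(z)}{\varepsilon},
\]
and this lies in $\cO$ by Proposition~\ref{prop:U}.

Suppose instead that $z=V_+(x)$ with $x\notin W$. Then $U_+$ is smooth near $z$, with $U_+(z)=x$ and $dU_+(z)=dV_+(x)^{-1}$. From \eqref{eq:X},
\[
(U_+\circ\gamma)'(t)=\frac{b\,\chi(x)}{s(X(x))}\,X(x)+dU_+(z)\bigl[b(1-\chi(x))e_3+o\bigr].
\]
The vector in brackets belongs to $\cO\subseteq\Lambda_+$. By Proposition~\ref{prop:U}, the derivative $dU_+(z)$ maps $\Lambda_+$ into $\cO$. So in both cases $(U_+\circ\gamma)'(t)$ has the required form.
\end{proof}

Let $\cK$ be the convex cone generated by $\cO$ and $\cS$. It is finitely generated, hence closed. The linear function $\ell(u)=u_1+u_2+5u_3$ is positive on each generator, so
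\begin{equation}\label{eq:pointed}
|u|\leq C\,\ell(u)\qquad\text{for all }u\in\cK.
\end{equation}

\begin{proposition}\label{prop:upper}
For every finite word $c$ and every $v\in\rho(X)$, we have $B_c^{-1}v\in\cK$.
\end{proposition}

\begin{proof}
For $c=c_1\cdots c_k$ let $U_c=U_{c_k}\circ\cdots\circ U_{c_1}$, so that $U_c-B_c^{-1}$ is bounded. Every integral curve $\gamma$ of $X$ is subordinate, so by Proposition~\ref{prop:sub} the curve $U_c\circ\gamma$ is subordinate too. Its derivative lies in $\cK$ almost everywhere, and therefore
\[
U_c(\gamma(n))-U_c(\gamma(0))\in\cK\qquad\text{for all }n\geq0.
\]
Hence $B_c^{-1}(\gamma(n)-\gamma(0))$ is within a distance of $\cK$ which is bounded independently of $\gamma$ and $n$. Divide by $n$ and pass to the limit along a sequence of orbit segments defining $v$.
\end{proof}

\begin{theorem}\label{thm:main}
There is a $C^1$ diffeomorphism of $\T^2$, isotopic to the identity, whose rotation set has uncountably many extreme points. More precisely, for all sufficiently large $N$, every point of the Cantor set $\cE$ of Example~\ref{ex:cantor} is an extreme point of $\rho(X)$.
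\end{theorem}

\begin{proof}
Fix an infinite word $\omega$, and let $c(k)$ be its prefix of length $k$. By Proposition~\ref{prop:lower}, $v_\omega\in\rho(X)$. Since $v_\omega\in\beta_{c(k)}(\cS)$, equation \eqref{eq:mult} gives
\begin{equation}\label{eq:zero}
\bigl|B_{c(k)}^{-1}v_\omega\bigr|\leq2\,(2/Q)^k\longrightarrow0.
\end{equation}
Suppose that $v_\omega+u$ and $v_\omega-u$ both belong to $\rho(X)$. We must show that $u=0$.

By Proposition~\ref{prop:upper}, the two vectors $B_{c(k)}^{-1}(v_\omega\pm u)$ lie in $\cK$, so $\ell$ is nonnegative on both. Their sum tends to zero by \eqref{eq:zero}. Thus $\ell$ tends to zero on each of them, and by \eqref{eq:pointed} each of them tends to zero. Subtracting gives $B_{c(k)}^{-1}u\to0$.

On the other hand $u_3=0$, so $u$ is flat. Applying Proposition~\ref{prop:linear} once for each letter of $c(k)$ gives $|B_{c(k)}^{-1}u|\geq|u_\perp|$ for all $k$. Hence $u=0$.
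\end{proof}

We finish with the consequences for invariant measures. Let $f$ be the diffeomorphism defined by $X$, with lift $F$. The rotation vector of an $f$-invariant probability measure $\nu$ is $\int(F(z)-z)\,d\nu(z)$. Misiurewicz and Ziemian \cite{mz} showed that every extreme point of $\rho(F)$ is the rotation vector of an ergodic measure.

\begin{corollary}\label{cor:measures}
Every point of $\cE$ is the rotation vector of a nonatomic ergodic measure of $f$, and none is the rotation vector of a periodic orbit. The set $\rho(X)$ is not the convex hull of a countable set.
\end{corollary}

\begin{proof}
If $v_\omega$ were rational, some positive multiple $qv_\omega$ would lie in $\Z^3$. The vectors $B_{c(k)}^{-1}qv_\omega$ would then be nonzero integer vectors, contradicting \eqref{eq:zero}. Periodic orbits have rational rotation vectors, and an ergodic measure with an atom is carried by a periodic orbit. With Theorem~\ref{thm:main}, this proves the first statement. For the second, any set whose convex hull is $\rho(X)$ contains all of its extreme points.
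\end{proof}

\section{Future work}\label{sec:future}

Our cones control the rotation set near $\cE$ but leave some room over the gaps of $\cE$, and we have not determined the boundary there. Can the construction be modified to produce a strictly convex rotation set, or a disk? This seems to need a way of inserting a new copy in the middle of an edge, whereas we have only split vertices.

The estimates in Proposition~\ref{prop:field} control one derivative of the field, and the flow is not designed to preserve volume. Can a $C^2$ diffeomorphism, or an area-preserving homeomorphism, have a rotation set with uncountably many extreme points?

\end{document}
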